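\documentclass[10pt,letterpaper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bw}{\mathsf{bw}}
\newcommand{\tw}{\mathsf{tw}}
\newcommand{\bigc}{\mathsf{big}}
\newcommand{\lo}{\mathsf{lo}}
\newcommand{\hi}{\mathsf{hi}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\osc}{\mathsf{osc}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Ftwo}{\mathbb{F}_2}

\title{Computing branchwidth on all proper minor-closed classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Seymour and Thomas showed that branchwidth is \textsf{NP}-hard to compute in general and polynomial on planar graphs. Thilikos and Wiederrecht approximated it within an additive constant on graphs that exclude a toroidal and a projective-planar minor. They conjectured that an exact polynomial algorithm exists when one excluded minor embeds in both surfaces. We prove this conjecture with no assumption on the excluded minor: for every graph $H$, the branchwidth of an $H$-minor-free graph can be computed exactly in polynomial time. In particular, branchwidth is polynomial on every fixed surface. The algorithm decides whether a tangle of given order exists by solving polynomially many systems of linear equations over $\Ftwo$.
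\end{abstract}

\section{Introduction}

A \emph{branch decomposition} of a graph $G$ is a tree whose internal vertices have degree three and whose leaves are the edges of $G$. Each edge of the tree splits $E(G)$ in two, and its \emph{order} is the number of vertices of $G$ incident with both parts. The \emph{branchwidth} $\bw(G)$ is the least $k$ for which some branch decomposition has all orders at most $k$. Robertson and Seymour~\cite{GM10} proved that branchwidth is exactly dual to tangles, and that it is tied to treewidth by
\begin{equation}\label{eq:tw}
\bw(G)\le \tw(G)+1\le \tfrac32\,\bw(G)\qquad\text{whenever }\bw(G)\ge2 .
\end{equation}
This paper determines the minor-closed classes on which branchwidth can be computed efficiently.

\subsection{Known algorithms for branchwidth}

\paragraph{Exact algorithms.}
Seymour and Thomas~\cite{ST} proved that computing branchwidth is \textsf{NP}-hard, and they solved the planar case in polynomial time with their Ratcatcher algorithm. Bodlaender and Thilikos~\cite{BT} test $\bw(G)\le k$ in linear time for every fixed $k$. As pointed out in~\cite{TW}, the work of Demaine, Hajiaghayi, Nishimura, Ragde, and Thilikos~\cite{DHNRT} extends the planar result to classes excluding a graph that can be drawn with one crossing. We know of no earlier polynomial algorithm for toroidal graphs or for $K_6$-minor-free graphs.

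\paragraph{Approximation algorithms.}
On general graphs, Bonnet~\cite{Bonnet} recently showed that every constant-factor approximation is \textsf{NP}-hard. On $H$-minor-free graphs, Feige, Hajiaghayi, and Lee~\cite{FHL} obtained the factor $\Ocal(|V(H)|^2)$. Gorsky, Stamoulis, Thilikos, and Wiederrecht~\cite{GSTW} improved this to $g_H+\varepsilon$, where $g_H$ is the Euler genus of $H$. The work closest to ours is that of Thilikos and Wiederrecht~\cite{TW}. They achieve a constant additive error, in cubic time, on classes that exclude both a toroidal and a projective-planar graph. They conjecture that the error can be removed for $H$-minor-free graphs when $H$ embeds in both surfaces, and they propose $H=K_6$ as a first case.

\subsection{Computing branchwidth}

We remove both the error and the restriction on the excluded minor.

\begin{theorem}\label{main}
For every graph $H$, there is a polynomial-time algorithm that, given an $H$-minor-free graph $G$, outputs $\bw(G)$.
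\end{theorem}

The degree of the polynomial depends on $H$. Theorem~\ref{main} proves the conjecture of~\cite{TW}, and it applies to the graphs on any fixed surface. Together with the hardness result of~\cite{ST}, it gives a dichotomy.

\begin{corollary}
Assume $\mathsf{P}\ne\mathsf{NP}$. Branchwidth is computable in polynomial time on a minor-closed class if and only if that class is not the class of all graphs.
\end{corollary}

By~\eqref{eq:tw}, we also obtain an approximation factor for treewidth that does not depend on $H$.

\begin{corollary}
For every graph $H$, there is a polynomial-time algorithm that, given an $H$-minor-free graph $G$, outputs a number $b$ with $b\le\tw(G)+1\le\frac32 b$.
\end{corollary}

\subsection{The combinatorial results behind the algorithm}

Our first observation is that ``$\bw(G)>k$'' is equivalent to the solvability of a linear system over $\Ftwo$. It has one unknown for each edge set of order at most $k$, and one equation for each partition of $E(G)$ into three such sets. Two results compress this system to polynomial size.

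The first (Theorem~\ref{extend}) says that only \emph{tame} partitions matter. Roughly, these are the partitions whose boundary is a network of bounded depth in the surface provided by the Graph Minor Structure Theorem. We cut such a boundary into a bounded number of short fragments and record only a \emph{signature} of each. The second result (Lemmas~\ref{levels} and~\ref{invariant}) says that a fragment can be replaced by any other with the same signature without changing the decision of a tangle. For the answer to be exact, the replacement must not increase the order by separating the edges at an apex vertex. We ensure this by including boundedly many power sums in the signature.

Several ingredients come from earlier work. Reducing to unbreakable graphs is the method of recursive understanding~\cite{KT,LRSZ}. Breaking ties between separations goes back to~\cite{GM10}, and describing a tangle by a well-linked set is standard~\cite{Reed}. Searching for cuts through their homology classes and through signed sums along their boundaries appears in the work of Park and Phillips~\cite{PP}, Patel~\cite{Patel}, and Erickson and Nayyeri~\cite{EN}. Replacing short fragments one at a time is modelled on Birkhoff's curve shortening.

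Section~\ref{sec:alg} derives Theorem~\ref{main} from a statement about unbreakable graphs, which is proved in Section~\ref{sec:proof}. Section~\ref{sec:end} lists some open questions.

\section{Tangles and algorithms}\label{sec:alg}

Graphs are finite and simple, apart from an auxiliary embedded graph in Section~\ref{sec:proof}. We write $V=V(G)$, $E=E(G)$, and $n=|V|$, and $\delta(v)$ is the set of edges at $v$. A \emph{separation} is a pair $(P,Q)$ with $P\cup Q=V$ and no edge between $P\setminus Q$ and $Q\setminus P$; its order is $|P\cap Q|$.

For $X\subseteq E$, let $\overline X=E\setminus X$, let $V(X)$ be the set of ends of edges in $X$, and let $\partial X=V(X)\cap V(\overline X)$. The \emph{order} of $X$ is $\lambda(X)=|\partial X|$. The function $\lambda$ is symmetric and submodular. A \emph{triple} is a partition $(X_1,X_2,X_3)$ of $E$ into three possibly empty sets, which we also view as a colouring of the edges. It is a \emph{$k$-triple} if all parts have order at most $k$. A vertex that lies in one of the sets $\partial X_i$ lies in at least two of them.

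\subsection{Tangles and parity functions}

\begin{definition}[Tangle]
Let $k\ge2$. A \emph{$k$-tangle}, usually called a tangle of order $k+1$, declares one of $X,\overline X$ \emph{big} and the other \emph{small} whenever $\lambda(X)\le k$. Single edges must be small, and any three big sets must have a common edge.
\end{definition}

\begin{proposition}[Robertson and Seymour~\cite{GM10}]\label{duality}
For $k\ge2$, a graph $G$ has a $k$-tangle if and only if $\bw(G)>k$.
\end{proposition}

Fix a $k$-tangle. Exactly one part of each $k$-triple is big, and a set of order at most $k$ that is covered by two small sets is small. For $S\subseteq V$ with $|S|\le k$, partition $E$ into the single edges inside $S$ and the sets of edges incident with the individual components of $G-S$. Every union of classes has order at most $k$, so exactly one class is big. It belongs to a component of $G-S$, whose vertex set we denote by $\bigc(S)$. Any two sets $\bigc(S)$ intersect or are adjacent. Hence $S\subseteq S'$ implies $\bigc(S')\subseteq\bigc(S)$. Also, by the Helly property of subtrees, every tree decomposition has a bag that meets all the sets $\bigc(S)$.

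\begin{definition}[Parity function]
A \emph{$k$-parity function} is a map $\tau\colon\{X\subseteq E:\lambda(X)\le k\}\to\Ftwo$ such that $\tau(X)=0$ whenever $|X|\le1$, and
\begin{equation}\label{eq:parity}
\tau(X_1)+\tau(X_2)+\tau(X_3)=1
\end{equation}
for every $k$-triple $(X_1,X_2,X_3)$.
\end{definition}

Equation~\eqref{eq:parity} gives $\tau(\overline X)=\tau(X)+1$. It also gives $\tau(X\cup Y)=\tau(X)+\tau(Y)$ for disjoint $X,Y$ whenever the three values are defined.

\begin{lemma}\label{parity}
For $k\ge2$, a graph $G$ has a $k$-parity function if and only if $\bw(G)>k$.
\end{lemma}

\begin{proof}
The indicator function of the big sets of a $k$-tangle is a $k$-parity function. Conversely, suppose that $G$ has a $k$-parity function $\tau$ and a branch decomposition of width at most $k$. Root the tree at the midpoint of an edge. By induction, $\tau$ vanishes on the set of leaves below every vertex. At the root this contradicts $\tau(E)=1$.
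\end{proof}

\subsection{Unbreakable graphs}

A graph $G$ is \emph{$(s,c)$-unbreakable} if, for every set $S$ of at most $c$ vertices, some component of $G-S$ contains all but at most $s$ vertices of $G$. We call it the \emph{giant} component.

\begin{lemma}\label{unbreakable}
For every $c\ge2$, there are an integer $s$ and a polynomial-time algorithm that, given $G$, outputs a list of minors of $G$ with the following properties. Each member is $(s,c)$-unbreakable or has at most $s$ vertices. For every $k\ge c$, we have $\bw(G)>k$ if and only if some member has branchwidth greater than $k$.
\end{lemma}

\begin{proof}
Consider a graph $F$ with at most $c$ numbered \emph{roots}. A \emph{demand} assigns a subset of $\{1,2,3\}$ to each root. Given a demand and a $3$-colouring of $E(F)$, a vertex \emph{sees} the colours of its edges and, if it is a root, those in its demand. It is \emph{mixed} if it sees at least two colours. Let $a_i$ be the number of mixed vertices that see $i$. The \emph{profile} of $F$ lists, for every demand, the coordinatewise minimal vectors $(a_1,a_2,a_3)$.

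Each minimal vector is attained with at most $3c$ mixed vertices. Indeed, suppose that $a_1\le a_2\le a_3$. If $a_1\ge c$, give all edges colour $1$; then only roots are mixed. If $a_1<c$ and $a_2\ge2c$, change colour $3$ to colour $2$ on all edges; then $a_1$ is unchanged and fewer than $2c$ vertices are mixed. In neither case does a coordinate increase. In the remaining case, at most $a_1+a_2<3c$ vertices are mixed already.

Thus there are finitely many profiles. The profile is computable in polynomial time: guess the set $U$ of mixed vertices and the colours each may see, and check that every component of $F-U$ and every edge inside $U$ can be given one colour compatible with the guess and the demand.

No $a_i$ increases when we delete an edge, delete an isolated non-root, or contract an edge with at most one root end. So if a rooted minor of $F$ has the profile of $F$, then so do all intermediate minors. We can therefore greedily \emph{shrink} $F$ to a minor-minimal rooted graph with the same profile. The minimal graphs of one profile form an antichain, which is finite by the labelled form of the Graph Minor Theorem~\cite{GM20,GM23}. Hence shrunken graphs have at most $s_0$ vertices, where $s_0$ depends only on $c$. Put $s_1=2s_0+c$ and $s=2s_1$.

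Suppose that $G$ has a separation $(P,Q)$ of order at most $c$ with $|P|,|Q|>s_1$. We can find one by trying all separators and solving a subset-sum problem on the component sizes. Let $G_P$ arise from $G$ by shrinking $G[Q]$ with roots $P\cap Q$, and define $G_Q$ symmetrically. Both are minors of $G$.

We claim that if $G$ has a $k$-tangle, then one of $G_P,G_Q$ has branchwidth greater than $k$. By symmetry, assume that $\bigc(P\cap Q)\subseteq P$. Then $E_0=E\setminus E(G[Q])$ is big. For a set $X'\subseteq E(G_P)$ of order at most $k$, put $\tau(X')=0$ if $X'\cap E_0$ is contained in a small set of $G$, and $\tau(X')=1$ otherwise. Let $(X'_1,X'_2,X'_3)$ be a $k$-triple of $G_P$. Its colours on $E_0$ define a demand. As the profiles agree, some $k$-triple $(X_1,X_2,X_3)$ of $G$ has the same colours on $E_0$. If $X_i$ is small, then $\tau(X_i')=0$. If $X_i$ is big, then $X_i\cap E_0$ meets every big set, so $\tau(X'_i)=1$. Thus $\tau$ is a $k$-parity function, and Lemma~\ref{parity} proves the claim.

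Replace $G$ by $G_P$ and $G_Q$, and repeat on the members of the list. Both new graphs have more than $s_1$ vertices, and together they have at most $n+s_1$. So the sum of the positive numbers $|V(G')|-s_1$ over the members $G'$ never increases, and there are at most $n$ steps.

Finally, let $G'$ be a final member with more than $s$ vertices, and let $|S|\le c$. Add the components of $G'-S$ to $S$ one at a time until the set has more than $s_1$ vertices. At most $s_1$ vertices remain, so the last component added misses at most $s$ vertices.
\end{proof}

\subsection{Anchors}

We next compute vertex sets that tell us which sets of small order are big.

\begin{definition}[Anchor]
A set $W\subseteq V$ is a \emph{$\kappa$-anchor} of a $k$-tangle if $|W|>k/2$ and $|W\setminus\bigc(S)|\le\kappa|S|$ for every $S\subseteq V$ with $|S|\le k/\kappa$.
\end{definition}

\begin{proposition}[Feige, Hajiaghayi, and Lee~\cite{FHL}]\label{fhl}
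For every $H$, there are a constant $a\ge1$ and polynomial-time algorithms that compute, for an $H$-minor-free graph $G$,
\begin{enumerate}[label=(\roman*),nosep]
\item a tree decomposition whose bags have size at most $a(\bw(G)+1)$;
\item for a given non-empty $W\subseteq V$, a separation $(P,Q)$ with both sides meeting $W$ that minimizes $|P\cap Q|/(|W\cap P|\,|W\cap Q|)$ up to the factor $a$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{anchors}
For every $H$, there are a constant $\kappa\ge1$ and a polynomial-time algorithm that, given an $H$-minor-free graph $G$ and $k\ge2$, either correctly reports that $\bw(G)>k$, or outputs a list of sets containing a $\kappa$-anchor of every $k$-tangle of $G$.
\end{lemma}

\begin{proof}
Compute the decomposition of Proposition~\ref{fhl}(i). If a bag has more than $2ak$ vertices, then $\bw(G)>k$. Otherwise, process every non-empty bag as follows. To process $W$, compute the separation $(P,Q)$ of Proposition~\ref{fhl}(ii). If $4a|P\cap Q|\le\min\{|W\cap P|,|W\cap Q|\}$, process the non-empty sets among $W\setminus P$ and $W\setminus Q$. These are disjoint proper subsets of $W$, so the recursion has polynomial size. If the inequality fails, output $W$. In that case every separation $(P',Q')$ satisfies
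\begin{equation}\label{eq:linked}
\min\{|W\cap P'|,|W\cap Q'|\}\le 8a^2|P'\cap Q'|.
\end{equation}

Given a $k$-tangle, start at a bag $W_0$ that meets all the sets $\bigc(S)$. At each step move to $W\setminus P$ if $\bigc(P\cap Q)$ avoids $P$, and to $W\setminus Q$ otherwise. Each step discards at least $4a|P\cap Q|$ vertices, so the union $S_0$ of the separators used has size at most $k/2$. The final set $W$ contains $W_0\cap\bigc(S_0)$. Hence $W$ meets $\bigc(S\cup S_0)\subseteq\bigc(S)$ whenever $|S|\le k/2$. In particular, $|W|>k/2$.

Let $\kappa=16a^2+2$ and $|S|\le k/\kappa$. If $|W\cap\bigc(S)|\le8a^2|S|$, then $S'=S\cup(W\cap\bigc(S))$ has size at most $k/2$ and $\bigc(S')$ avoids $W$, which is impossible. Applying~\eqref{eq:linked} to $(S\cup\bigc(S),V\setminus\bigc(S))$ therefore gives $|W\setminus\bigc(S)|\le8a^2|S|$.
\end{proof}

\subsection{The exact algorithm}

The next theorem is proved in Section~\ref{sec:proof}.

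\begin{theorem}\label{engine}
For every $H$, there is $c\ge2$ such that, for all $s,\kappa\ge1$, there are an integer $k_0$ and a polynomial-time algorithm with the following specification. The input is an $H$-minor-free $(s,c)$-unbreakable graph $G$ without isolated vertices and with $\bw(G)>k_0$, an integer $k$ with $k_0\le k<n$, and a set $W\subseteq V$. The output is a system of linear equations over $\Ftwo$ such that
\begin{enumerate}[label=(\roman*),nosep]
\item if the system has a solution, then $\bw(G)>k$;
\item if $W$ is a $\kappa$-anchor of some $k$-tangle, then the system has a solution.
\end{enumerate}
\end{theorem}

\medskip\noindent\textbf{Theorem~\ref{main}} (restated). \emph{For every graph $H$, there is a polynomial-time algorithm that, given an $H$-minor-free graph $G$, outputs $\bw(G)$.}

\begin{proof}
Choose, in this order, $c$ from Theorem~\ref{engine}, $s$ from Lemma~\ref{unbreakable}, $\kappa$ from Lemma~\ref{anchors}, and $k_0\ge 2s+c$ from Theorem~\ref{engine}. It suffices to decide whether $\bw(G)>k$ for each $k<n$. For $k\le k_0$ we use the algorithm of Bodlaender and Thilikos~\cite{BT}.

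For $k>k_0$, we consider each graph in the list of Lemma~\ref{unbreakable} separately. Delete its isolated vertices, and discard it if it has at most $k$ vertices or branchwidth at most $k_0$. Otherwise it is $(s,c)$-unbreakable, and we apply Lemma~\ref{anchors}. Unless this already gives the answer, we build the system of Theorem~\ref{engine} for every set $W$ in the resulting list. By Proposition~\ref{duality}, the branchwidth exceeds $k$ if and only if one of these systems is solvable. Gaussian elimination decides this.
\end{proof}

\section{Proof of Theorem~\ref{engine}}\label{sec:proof}

In this section, the constants in $\Ocal(\cdot)$ depend only on $H$, $s$, and $\kappa$. The constant $k_0$ is chosen last and is large compared with all the others. We fix a numbering $\iota\colon E\to\{1,\dots,|E|\}$.

\subsection{Near-embeddings and charts}

An \emph{$\alpha$-near-embedding} of $G$ consists of a set $A$ of at most $\alpha$ \emph{apices}, a drawing of $G-A$ with crossings in a surface of Euler genus at most $\alpha$, and a family of closed disks. The disks have disjoint interiors, their boundaries meet the drawing and each other only in vertices, and each edge is drawn inside one disk. A \emph{node} is a vertex of $G-A$ that is interior to no disk. The subgraph drawn in a disk is a \emph{cell} if it has at most three nodes, and a \emph{vortex} otherwise. There are at most $\alpha$ vortices. A vortex with nodes $v_1,\dots,v_t$, in their order around the disk, has a path decomposition $(B_1,\dots,B_t)$ with $v_i\in B_i$ and $|B_i\cap B_{i+1}|\le\alpha$.

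We use the local structure theorem of Robertson and Seymour~\cite{GM16}, in the formulation of Kawarabayashi, Thomas, and Wollan~\cite{KTW}. For the algorithm, see Gorsky, Seweryn, and Wiederrecht~\cite[Theorem~15.1]{GSW}; for finding the initial wall, see~\cite{TWsurf}. These papers bound the depth of the vortices, from which the path decompositions are obtained by minimum cut computations~\cite{GM9}. The last sentence below is the part of their ``centrality'' condition that we need.

\begin{proposition}\label{structure}
For every $H$, there is $\alpha\ge1$ such that the following holds for every sufficiently large fixed $r$. Given an $H$-minor-free graph $G$ whose branchwidth is sufficiently large in terms of $r$, one can find an $r$-wall in $G$ and an $\alpha$-near-embedding of $G$ in polynomial time. If $(P,Q)$ is a separation of $G-A$ of order at most $2\alpha+1$ and $P$ lies in one cell or vortex, then $P\setminus Q$ contains no row of the wall.
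\end{proposition}

We set $c=3\alpha+1$ and apply this with $r>s+c$. For $(P,Q)$ as in the proposition, one of the $r$ disjoint rows avoids $A\cup(P\cap Q)$. That row has more than $s$ vertices, so it lies in the giant component. Therefore $|P|\le s$. In particular, \emph{every cell and every bag of a vortex has at most $s$ vertices}. Let $G^*$ be the giant component of $G-A$.

\begin{definition}[Chart]
The \emph{chart} $M$ is the following loopless multigraph. We call its vertices \emph{sites} and its edges \emph{links}. Each site $m$ has a \emph{bag} $\beta(m)\subseteq V\setminus A$.
\begin{itemize}[nosep]
\item Each node $v$ is a site with bag $\{v\}$.
\item Each non-empty cell is a site whose bag is its vertex set. It is joined to its nodes. Any two nodes of the cell are also joined by a link, called a \emph{side}.
\item Each vortex gives a path of \emph{ring sites} with bags $B_1,\dots,B_t$, where the $i$-th is joined to $v_i$. It also gives a \emph{hub} with empty bag, joined to all these ring sites.
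\end{itemize}
This graph can be drawn in the surface without crossings. We add links inside faces until it is connected, and then replace each face by disks. Thus $M$ is cellularly embedded in a surface of Euler genus at most $\alpha$.
\end{definition}

For $v\notin A$, let $M_v$ be the set of sites whose bags contain $v$. It induces a connected subgraph, and any two of its sites are at distance at most $6$ in $M$. Fix one of them as the \emph{home} of $v$. We also assign each $e\in E$ to a site $m(e)$. An edge of $G-A$ goes to its cell, or to a ring site of its vortex containing both ends. An edge with exactly one end $v$ outside $A$ goes to the home of $v$. Edges inside $A$ go anywhere. Each site receives $\Ocal(1)$ edges, and $m(e)\in M_v$ for all $e\in\delta(v)$.

Let $S\subseteq V\setminus A$. A side is \emph{flat} for $S$ if its ends lie in the same component of $G-A-S$. Let $J(S)$ arise from $M$ by contracting all flat sides. The images of the nodes outside $S$ are the \emph{regions} of $J(S)$. Every other vertex of $J(S)$ is a single site. If $S'\subseteq S$, then $J(S')$ is a contraction of $J(S)$.

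\begin{lemma}\label{path}
If $v$ and $v'$ are joined by a path of $G-A$ with at most $j$ vertices in $S$, then $M_v\cup M_{v'}$ has diameter $\Ocal(j+1)$ in $J(S)$.
\end{lemma}

\begin{proof}
Adjacent vertices of $G-A$ share a site, so it suffices to treat $j=0$. Cut the path at the vertices that belong to vortices. In a resulting subpath with at least two edges, all edges lie in cells, and consecutive nodes are joined by flat sides. So the subpath lies in one cell, or all its cells are adjacent to one region. Hence the sites of each subpath have bounded diameter in $J(S)$. If there are several subpaths, then all sites along the path are at bounded distance from one of the at most $\alpha$ hubs. They form a connected set, so their diameter is bounded as well.
\end{proof}

Call $S$ \emph{$j$-shallow} if any two vertices of $G^*$ are joined by a path of $G^*$ with at most $j$ vertices in $S$. In that case $J(S)$ has diameter $\Ocal(j+1)$. Indeed, it is connected, and it is covered by one ball of radius $\Ocal(j+1)$, the hubs, and at most $s$ sets $M_v$ with $v\notin V(G^*)$.

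We will also use the following consequence of bidimensionality.

\begin{proposition}[\cite{DFHT,FGT}]\label{dom}
For fixed $\alpha$ and $r$, a graph of Euler genus at most $\alpha$ that is covered by $\gamma$ balls of radius $r$ has treewidth $\Ocal(\sqrt\gamma)$.
\end{proposition}

\subsection{From tame triples to all triples}

The \emph{trace} of a triple is the set $(\partial X_1\cup\partial X_2\cup\partial X_3)\setminus A$. We show that a triple with a complicated trace can be simplified by recolouring a small part of the graph.

\begin{definition}[Pocket]
A \emph{pocket} of a triple with trace $S$ is a pair $(Z,R)$, with $Z\subseteq E$ and $A\subseteq R\subseteq V$, such that
\begin{enumerate}[label=(P\arabic*),nosep]
\item every $v\in\partial Z\setminus R$ lies in $S$, and the edges in $\delta(v)\setminus Z$ all have the same colour;
\item more than $5|R|$ vertices $v\in S\setminus R$ satisfy $\delta(v)\subseteq Z$.
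\end{enumerate}
\end{definition}

\begin{lemma}\label{exchange}
Let $(Z,R)$ be a pocket of $(X_1,X_2,X_3)$. There are an index $j$ and sets $\Delta_i\in\{\emptyset,X_i\cap Z\}$, for $i\ne j$, with the following property. Moving these two sets into $X_j$ gives a triple with smaller trace, in which each part is unchanged or has smaller order.
\end{lemma}

\begin{proof}
Let $\rho=|R|$ and $U=V(Z)\setminus R$, and let $I>5\rho$ be the number of vertices in (P2). Let $z_i$ count the vertices of $\partial Z\setminus R$ whose edges outside $Z$ have colour $i$, and let $a_i=|\partial X_i\cap U|$. Then $|S\cap U|=z_1+z_2+z_3+I$ and $a_1+a_2+a_3\ge2|S\cap U|$. So there is $j$ such that
\[a_j\ge z+\tfrac23 I,\qquad\text{where } z=\textstyle\sum_{i\ne j}z_i .\]
For $i\neq j$, put $\Delta_i=X_i\cap Z$ if $a_i>z_i+\rho$, and $\Delta_i=\emptyset$ otherwise. Let $(X_1',X_2',X_3')$ be the resulting triple. Only the vertices of $U\cup R$ are affected.

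Let $i\ne j$. If $a_i>z_i+\rho$, then $|\partial X_i'\cap U|\le z_i$, so $\lambda(X'_i)<\lambda(X_i)$. In either case, $|\partial X'_i\cap U|\le z_i+\rho$. The sets $\partial X'_i$ with $i\ne j$ cover the new trace, which therefore has at most $z+2\rho$ vertices in $U$. It follows that $\lambda(X'_j)-\lambda(X_j)\le3\rho-\frac23I<0$, and that the size of the trace changes by at most $3\rho-I<0$.
\end{proof}

\begin{lemma}\label{pocket}
There is a constant $p$ with the following property. Let $(X_1,X_2,X_3)$ be a triple with trace $S$ such that $B=\partial X_3\setminus A$ is $(2\alpha+2)$-shallow and $J(S)$ has diameter greater than $p$. Then there is a pocket $(Z,R)$ for which $N=R\cup(S\cap V(Z))$ satisfies $|N|<\frac23|S|$ and $|B\cup N|<|S|$.
\end{lemma}

\begin{proof}
Put $C=S\setminus B$, $J=J(S)$, and $w=\tw(J)+1$, and fix $v_0\in V(G^*)$. The implicit constants below do not depend on $p$. Since $S$ is $(2\alpha+2+|C|)$-shallow, we can make $|C|$ exceed any given constant by taking $p$ large.

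Every vertex of $G^*$ reaches $C\cup\{v_0\}$ by a path of $G^*$ with at most $2\alpha+3$ vertices in $S$. By Lemma~\ref{path}, $J$ is covered by $\Ocal(|C|)$ balls of bounded radius. So $w=\Ocal(\sqrt{|C|})$ by Proposition~\ref{dom}.

\smallskip\noindent\emph{Step 1: cutting $J$.}
Using balanced separators, choose $Q\subseteq V(J)$ of size $\Ocal(w)$ that contains all hubs, such that each component of $J-Q$ contains the homes of at most $|S|/10$ vertices of $S$ and of at most $|C|/10$ vertices of $C$. Let $\Lambda$ consist of the vertices of $J-Q$ that are not regions and have at least two neighbours in $Q$. For a component $Y$ of $J-Q-\Lambda$, let $d_Q(Y)$ and $d_\Lambda(Y)$ count its neighbours in $Q$ and in $\Lambda$, and let $d(Y)$ be their sum. Call $Y$ \emph{heavy} if $d(Y)\ge8$, and let $h$ be the number of heavy components.

Contract each heavy component to a vertex. A simple bipartite graph of Euler genus at most $\alpha$ with $\nu$ vertices has at most $2\nu+2\alpha$ edges. We apply this first to the edges between $Q$ and the heavy components, and then to the edges from $\Lambda$ to $Q$ and the heavy components. With sums over heavy $Y$, we get
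\[\sum d_Q(Y)\le2(|Q|+h+\alpha),\qquad 2|\Lambda|+\sum d_\Lambda(Y)\le2(|\Lambda|+|Q|+h+\alpha).\]
Hence $\sum(d(Y)-4)\le4(|Q|+\alpha)$, and so
\begin{equation}\label{eq:heavy}
\sum_{Y\text{ heavy}}d(Y)=\Ocal(w).
\end{equation}

\smallskip\noindent\emph{Step 2: a candidate pocket in each component.}
Fix any component $Y$ of $J-Q-\Lambda$, and view it also as a set of sites. Let $R=R_Y$ be the union of $A$ and the bags of those neighbours of $Y$ that are not regions. Then $|R|\le\alpha+s\,d(Y)=\Ocal(w)$. Call a node \emph{frozen} if it is not in $R$ and it belongs to a region that is a neighbour of $Y$. Such a region lies in $Q$.

Let $Z_0$ be the set of edges assigned to sites of $Y$. Let $F$ consist of the frozen nodes and all vertices reachable from them by paths that use edges of $Z_0$ and avoid $S\cup R$. Let $Z$ be the set of edges of $Z_0$ with no end in $F$. All edges incident with one component of $G-A-S$ have the same colour, so each region has a well-defined colour. We make three observations.

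\begin{enumerate}[label=(\alph*)]
\item \emph{If $v\in V(Z_0)\setminus R$ is not frozen, then $M_v\subseteq Y$.} The connected set $M_v$ meets $Y$. If it leaves $Y$, it contains a site in a neighbour of $Y$. That site is either a node in a region, and then it is $v$ and $v$ is frozen, or its bag lies in $R$.

\item \emph{A frozen node $v$ is in the bag of no ring site of $Y$.} Otherwise, follow the ring sites containing $v$ from $Y$ to the ring site of the same vortex that is joined to $v$. The latter is adjacent to the hub and to the region of $v$, so it lies in $Q\cup\Lambda$. Hence some ring site containing $v$ is a neighbour of $Y$, which gives $v\in R$.

\item \emph{Every edge of $Z_0\setminus Z$ is assigned to a cell of $Y$ that has a frozen node, and it has the colour of that node's region.} Follow a path in the definition of $F$. By (b), an edge of $Z_0$ at a frozen node is assigned to a cell of $Y$. The path stays in that cell until it reaches another node. This node is joined to the previous one by a flat side, so it is frozen too. Thus each vertex of $F$ is frozen, or is a non-node of a cell of $Y$ that lies in the same component of $G-A-S$ as a frozen node of that cell. This gives (c).
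\end{enumerate}

We verify (P1). Let $v\in\partial Z\setminus R$. Then $v\notin F$, so $M_v\subseteq Y$ and $\delta(v)\subseteq Z_0$ by (a). Each edge of $\delta(v)\setminus Z$ joins $v$ to $F$, and therefore $v\in S$. Apply (c) to these edges. If $v$ is not a node, they are all assigned to the one cell containing $v$. This cell is not in $\Lambda$, so it is adjacent to at most one region in $Q$. If $v$ is a node, it is joined by sides to all the frozen nodes given by (c). It is a vertex of $Y$ that is not a region, so again it is adjacent to at most one region in $Q$. In both cases the edges of $\delta(v)\setminus Z$ have a single colour.

Let $I_Y$ be the set of $v\in S$ such that $M_v\subseteq Y$ and no site of $M_v$ is adjacent to $Q$ in $J$. Such a vertex is not in $R$, and $\delta(v)\subseteq Z$ by (c). So if $|I_Y|>5|R|$, then $(Z,R)$ is a pocket. By (a), the vertices of $N\setminus R$ have their homes in $Y$. Since $|R|=\Ocal(\sqrt{|C|})$, we may assume that $|R|<|C|/2$. Thus $|N|<\frac35|S|$ and $|N\setminus B|<\frac35|C|$, as required.

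\smallskip\noindent\emph{Step 3: some candidate is a pocket.}
Suppose instead that $|I_Y|\le5|R_Y|$ for every $Y$. Mark the vertices of $Q$. Also mark the homes of $v_0$, of the vertices of $G-A$ outside $G^*$, and of the vertices in $I_Y$ for all heavy $Y$. By~\eqref{eq:heavy}, there are $\Ocal(w)$ marks.

From any $v\in V(G^*)$, follow a path of $G^*$ towards $v_0$. Stop at the first vertex that has a marked home, or has a site in or adjacent to $Q$. The sites of all earlier vertices form a connected set that avoids $Q$ and its neighbours, so they lie in one component $Y$. The earlier vertices that belong to $S$ lie in $I_Y$. There are none if $Y$ is heavy, and at most $5(\alpha+7s)$ otherwise. By Lemma~\ref{path}, every vertex of $J$ is at bounded distance from a mark.

Proposition~\ref{dom} now gives $w=\Ocal(\sqrt w)$, that is, $w=\Ocal(1)$. The connected graph $J$ is then covered by boundedly many balls of bounded radius. So its diameter is bounded, a contradiction for large $p$.
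\end{proof}

Fix such a constant $p$, large enough that $J(S)$ also has diameter at most $p$ for every $(2\alpha+2)$-shallow set $S$. Call $S\subseteq V\setminus A$ \emph{tame} if $J(S)$ has diameter at most $p$. An edge set $X$ is tame if $\partial X\setminus A$ is tame, and a triple is tame if its trace is. Subsets of tame vertex sets are tame, so the parts of a tame triple are tame. Sets with at most one edge are tame.

\begin{theorem}\label{extend}
Let $\tau_0$ map the tame edge sets of order at most $k$ to $\Ftwo$. Suppose that it vanishes on sets with at most one edge and satisfies~\eqref{eq:parity} for all tame $k$-triples. Then $\tau_0$ extends to a $k$-parity function.
\end{theorem}

\begin{proof}
Fix $e_0\in E$. Let $f(X)=\lambda(X)+\sum_e2^{-\iota(e)}$, where $e$ ranges over whichever of $X,\overline X$ avoids $e_0$. The added term is smaller than $1$ and is the cut function of a weighted star on $E$. So $f$ is symmetric and submodular, and $f(X)=f(Y)$ only if $Y\in\{X,\overline X\}$.

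We define $\tau$ on the pairs $\{X,\overline X\}$ of order at most $k$ by increasing value of $f$, starting with $\tau(\emptyset)=0$ and $\tau(E)=1$. We maintain that $\tau(\overline X)=\tau(X)+1$, that $\tau$ agrees with $\tau_0$ on tame sets, and that~\eqref{eq:parity} holds whenever its terms are defined. Let $\{X,\overline X\}$ be the next pair and let $B=\partial X\setminus A$. Call $Y$ \emph{lower} if $f(Y)<f(X)$. Then $\tau$ is additive on two disjoint lower sets whose union is lower. A \emph{split} is a triple with two lower parts and with third part $X$ or $\overline X$. We must choose $\tau(X)$ so that all splits satisfy~\eqref{eq:parity}.

\smallskip\noindent\emph{Case 1: $B$ is $(2\alpha+2)$-shallow.}
Then $X$ is tame, and we put $\tau(X)=\tau_0(X)$. Suppose that some split $(X_1,X_2,X_3)$ violates~\eqref{eq:parity}, and choose one whose trace $S$ is smallest. It is not tame. Take $(Z,R)$ and $N$ from Lemma~\ref{pocket}. Take $j$, the sets $\Delta_i$, and the new triple $(X_1',X_2',X_3')$ from Lemma~\ref{exchange}, and let $\Delta_j$ be the union of the other two sets $\Delta_i$.

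By (P1), $\partial\Delta_i\subseteq N$ for all $i$. Also $2|S|\le\sum_i\lambda(X_i)\le3\lambda(X)$, so $|N|<\lambda(X)$. Hence the three sets $\Delta_i$ are lower, and $\sum_i\tau(\Delta_i)=0$. For $i=1,2$, both $X_i$ and $X_i'$ are lower, so $\tau(X_i')=\tau(X_i)+\tau(\Delta_i)$.

If $\Delta_3=\emptyset$, the new triple is a violating split with smaller trace, a contradiction. Otherwise $X_3'$ is lower, so the new triple satisfies~\eqref{eq:parity}. This forces $\tau(X_3')\ne\tau(X_3)+\tau(\Delta_3)$. Thus the split $(X_3',\Delta_3,\overline{X_3})$ if $j\ne3$, or $(\overline{X_3'},\Delta_3,X_3)$ if $j=3$, violates~\eqref{eq:parity}. Its trace lies in $B\cup N$, which is again smaller than $S$.

\smallskip\noindent\emph{Case 2: $B$ is not $(2\alpha+2)$-shallow.}
Call $Y\subseteq X$ \emph{good} if $Y$ and $X\setminus Y$ are lower. We first show that $\tau(Y)+\tau(X\setminus Y)$ is the same for any two good sets $Y,Y'$. If $Y\subseteq Y'$, then
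\[f(Y'\setminus Y)\le f(Y')+f(X\setminus Y)-f(X)<f(X),\]
and additivity gives the equality. Additivity also gives it if the four sets into which $Y$ and $Y'$ cut $X$ are all lower. In the remaining case we may assume, after complementing $Y$ or $Y'$ within $X$, that $T=X\setminus(Y\cup Y')$ is not lower. By symmetry and submodularity,
\[f(X\setminus(Y\cap Y'))+f(T)\le f(X\setminus Y)+f(X\setminus Y'),\qquad f(Y\cap Y')+f(T)\le f(Y)+f(X\setminus Y').\]
So $Y\cap Y'$ is good, and we apply the nested case twice. The same argument works for $\overline X$. It therefore suffices to satisfy one split with third part $\overline X$ and one with third part $X$.

Choose $x,y\in V(G^*)$ such that every $x$--$y$ path of $G^*$ has at least $2\alpha+3$ vertices in $B$. For $v\in V(G^*)$, let $d(v)$ be the least number of vertices of $B$ on an $x$--$v$ path of $G^*$. Let $Z$ consist of the edges with an end $v\in V(G^*)$ satisfying $d(v)\le\alpha+1$. Then $\partial Z\subseteq A\cup B$. On an optimal $x$--$y$ path, the $i$-th vertex of $B$ has $d=i$. So $\alpha+1$ vertices of $B$ have all their edges in $Z$, and another $\alpha+1$ have none in $Z$.

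Consequently, each of $Z$, $\overline Z$, and their four intersections with $X$ and $\overline X$ has order at most $|A|+|B|-(\alpha+1)$, and is lower. Put $\tau(X)=\tau(X\cap Z)+\tau(X\setminus Z)$ and $\tau(\overline X)=\tau(\overline X\cap Z)+\tau(\overline X\setminus Z)$. These values add up to $\tau(Z)+\tau(\overline Z)=1$, so one split of each kind is satisfied. If $X$ is tame, then so is the triple $(X\cap Z,X\setminus Z,\overline X)$, whose trace is $B$. Hence $\tau(X)=\tau_0(X)$ in that case.
\end{proof}

\subsection{Encoding edge sets}

We now represent edge sets by integer vectors that can be cut into fragments and added up again. Orient the links arbitrarily. A \emph{half-link} is a pair $h=(\ell,m)$ of a link and one of its two sites. A \emph{vector} $x$ has the following integer coordinates \emph{on} each link $\ell$: a number $\xi(\ell)$ and, for both half-links $h=(\ell,m)$, numbers
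\[\lo_h(v),\ \hi_h(v)\quad\text{for }v\in\beta(m),\qquad\qquad u_h(e)\quad\text{for }e\text{ with }m(e)=m .\]
One should think of $\xi$ as a difference of heights between sites. Relative to the height of the site, $u_h(e)$ is the height of $e$, and $\lo_h(v)$ and $\hi_h(v)$ bound the heights of the edges at $v$. A vector is \emph{admissible} if
\begin{enumerate}[label=(A\arabic*),nosep]
\item $\lo_h(v)\le\hi_h(v)$, and $\lo_h(v)\le u_h(e)\le\hi_h(v)$ for $e\in\delta(v)$, whenever these coordinates exist;
\item $\lo_h(v)=\lo_{h'}(v)+\xi(\ell)$ and $\hi_h(v)=\hi_{h'}(v)+\xi(\ell)$ whenever $\ell$ goes from $m$ to $m'$, $h=(\ell,m)$, $h'=(\ell,m')$, and $v\in\beta(m)\cap\beta(m')$.
\end{enumerate}
Sums of admissible vectors are admissible. So is the restriction $x|P$ of an admissible vector to a set $P$ of links, obtained by setting the coordinates on all other links to zero.

A \emph{junction} is a face of $M$ or a \emph{corner}, that is, a pair of cyclically consecutive half-links at a site. Each link is incident with at most six junctions. The \emph{check} of $x$ at a face is the signed sum of $\xi$ along its boundary. The check at a corner is the difference between the lists of coordinates $\lo,\hi,u$ of its two half-links. By Euler's formula, the face boundaries and at most $\alpha$ further cycles span the rational cycle space of $M$. We fix such cycles and count the signed sums of $\xi$ along them as further checks. A vector is \emph{closed} if all its checks vanish.

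Fix a spanning tree of $M$ with root $m_0$, and one half-link $h(m)$ at each site $m$. Let $y_x(m)$ be the signed sum of $\xi$ along the tree path from $m_0$ to $m$. Write $h_v=h(m)$ for the home $m$ of $v$. Define
\[\hat x(e)=y_x(m(e))+u_{h(m(e))}(e),\qquad \cost(x)=\sum_{v\notin A}\bigl(\hi_{h_v}(v)-\lo_{h_v}(v)\bigr).\]
Both are linear in $x$. For $z\colon E\to\mathbb Z$, let
\begin{equation}\label{eq:coarea}
\osc(z)=\sum_{v\notin A}\Bigl(\max_{\delta(v)}z-\min_{\delta(v)}z\Bigr)=\sum_{t\in\mathbb Z}\bigl|\partial\{z\ge t\}\setminus A\bigr| .
\end{equation}

\begin{lemma}\label{osc}
Let $x,x'$ be admissible vectors with the same checks, and let $\gamma$ be the sum of the absolute values of the entries of their corner checks. Then $\osc(\hat x-\hat x')\le\cost(x)+\cost(x')+2\gamma$. In particular, $\osc(\hat x)\le\cost(x)$ if $x$ is admissible and closed.
\end{lemma}

\begin{proof}
The vector $d=x-x'$ is closed. So its $\xi$-coordinates are the differences of $y_d$ along all links, and its other coordinates agree on all half-links at any one site. It also satisfies (A2). Since $M_v$ is connected, the number $b_v=y_d(m)+\lo_{h(m)}(v)$, computed in $d$, does not depend on $m\in M_v$.

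Let $\omega(v)$ and $\omega'(v)$ be the maxima of $\hi_h(v)-\lo_h(v)$ over $h$ in $x$ and in $x'$. For $e\in\delta(v)$ and $h=h(m(e))$, the number $\hat d(e)-b_v$ is the value of $u_h(e)-\lo_h(v)$ in $x$ minus its value in $x'$. By (A1), it lies in $[-\omega'(v),\omega(v)]$. Hence $\osc(\hat d)\le\sum_v(\omega(v)+\omega'(v))$.

By (A2), the difference $\hi_h(v)-\lo_h(v)$ does not change along a link inside $M_v$. Its change across a corner is bounded by the absolute values of the two entries for $v$ in that check. Therefore $\sum_v\omega(v)\le\cost(x)+\gamma$, and likewise for $x'$. The last assertion is the case $x'=0$.
\end{proof}

For each site $m$ fix an edge $e_m\in E$, chosen in $\delta(m)$ if $m$ is a node. Let $X\subseteq E$ have indicator function $\chi$. The \emph{code} $x^X$ of $X$ is given by
\begin{gather*}
\xi(\ell)=\chi(e_{m'})-\chi(e_m)\quad\text{for a link $\ell$ from $m$ to $m'$},\\
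\lo_h(v)=\min_{\delta(v)}\chi-\chi(e_m),\qquad \hi_h(v)=\max_{\delta(v)}\chi-\chi(e_m),\qquad u_h(e)=\chi(e)-\chi(e_m)
\end{gather*}
for a half-link $h$ at $m$. It is admissible and closed, and its entries lie in $\{-1,0,1\}$. With $\theta^X=\chi(e_{m_0})$, we have
\begin{equation}\label{eq:code}
\theta^X+\hat x^X=\chi\qquad\text{and}\qquad\cost(x^X)=|\partial X\setminus A| .
\end{equation}
The code vanishes on every side that is flat for some $S\supseteq\partial X\setminus A$.

Three admissible vectors are \emph{balanced} if the $\xi$-coordinates and $u$-coordinates of their sum vanish. Balanced vectors satisfy $\hat x_1+\hat x_2+\hat x_3=0$. The codes of the parts of a triple are balanced.

The next lemma is the reason for restricting attention to tame sets.

\begin{lemma}\label{clusters}
There is a constant $D_0$ with the following property. Let $S$ be tame, and let $L$ be the set of links that are not flat for $S$. Then there is a rooted binary tree with leaf set $L$ such that, for the set $K$ of leaves below any vertex, at most $D_0$ junctions are incident with both $K$ and $L\setminus K$.
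\end{lemma}

\begin{proof}
Form a graph on the sites, links, and faces of $M$. Join each link to its two sites, to its faces, and to the links with which it forms a corner. This is the medial graph of $M$ with a vertex added in every face, so its Euler genus is at most $\alpha$. Contract every flat link together with its two sites. The result has diameter at most $2p+4$, so it has bounded treewidth by Proposition~\ref{dom}. The faces and the links of $L$ remain distinct vertices.

Take a rooted binary tree decomposition of bounded width in which each link of $L$ is assigned its own leaf, whose bag contains it. These leaves induce the required tree. Indeed, consider a tree edge with adhesion set $T$, and a junction incident with links assigned to both sides. This junction is a face in $T$ or is incident with a link in $T$. There are at most $6|T|$ such junctions.
\end{proof}

We call the sets $K$ in Lemma~\ref{clusters} the \emph{clusters} of $S$.

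\subsection{The linear system}

Put
\[\varepsilon=\frac1{10\kappa(\alpha+1)},\qquad q=\lceil6/\varepsilon\rceil+1,\qquad D=(2q+1)D_0 .\]
Let $W^*=W\cap V(G^*)$, and fix an edge $g_w\in\delta(w)$ for each $w\in W^*$. The \emph{signature} $\sigma(x)$ of a vector $x$ consists of its checks, its cost, and the following \emph{anchor sum} and \emph{moments}:
\[\sum_{w\in W^*}\hat x(g_w),\qquad\qquad\sum_{e\in\delta(a)}\iota(e)^j\,\hat x(e)\quad\text{for }a\in A,\ 0\le j\le2s^2 .\]
The map $\sigma$ is linear. Let $\Omega=n^{\Ocal(1)}$ bound the absolute values of the entries of $\sigma(x)$ over all vectors $x$ with entries in $\{-1,0,1\}$. A signature is \emph{short} if its entries have absolute value at most $\Omega$, its corner checks have entries in $[-2,2]$, and at most $D$ junctions have a non-zero check. There are $n^{\Ocal(1)}$ short signatures.

An \emph{atom} is a balanced triple of vectors with entries in $\{-1,0,1\}$ that all vanish outside one common link. There are $\Ocal(1)$ atoms for each link. We compute a set $\Rcal$ of triples of short signatures as follows. Start with those signature triples of atoms whose three members are short. Then, as long as possible, add the sum of two elements of $\Rcal$ if its three members are short. This takes polynomial time. Every element of $\Rcal$ is the signature triple of three balanced vectors. A signature is \emph{available} if it occurs in an element of $\Rcal$.

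\begin{definition}[Type]
Consider a tuple $(\theta;\sigma_1,\dots,\sigma_q)$ with $\theta\in\{0,1\}$ and available signatures $\sigma_i$, and let $\sigma=\sum_i\sigma_i$. An apex $a$ is \emph{quiet} if there is $b\in\{0,1\}$ such that, for all $0\le j\le2s^2$, the $j$-th moment at $a$ in $\sigma$ equals $(b-\theta)\sum_{e\in\delta(a)}\iota(e)^j$. The tuple is a \emph{type} if
\begin{enumerate}[label=(T\arabic*),nosep]
\item each $\sigma_i$ has cost at most $\varepsilon k$;
\item all checks of $\sigma$ vanish;
\item the cost of $\sigma$ plus the number of apices that are not quiet is at most $k$.
\end{enumerate}
\end{definition}

Our system has an unknown $t(T)\in\Ftwo$ for every type $T$, and the following equations.
\begin{enumerate}[label=(E\arabic*)]
\item $t(T)=t(T')$ if $T$ and $T'$ have the same $\theta$ and their signatures are, respectively, the row sums and the column sums of a $q\times q$ array of available signatures.
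\item $t(T_1)+t(T_2)+t(T_3)=1$ for types $T_i=(\theta_i;\sigma_{i1},\dots,\sigma_{iq})$ such that exactly one $\theta_i$ equals $1$ and $(\sigma_{1j},\sigma_{2j},\sigma_{3j})\in\Rcal$ for every $j$.
\item $t(T)=0$ for every type $T=(\theta^X;\sigma(x^X),0,\dots,0)$ with $|X|\le1$.
\end{enumerate}
Since $q$ is a constant, the system can be written down in polynomial time.

\subsection{From solutions to parity functions}

\begin{proof}[Proof of Theorem~\ref{engine}(i)]
For $X\subseteq E$, let $L_X$ be the set of links on which $x^X$ is non-zero. The \emph{$X$-interface} of a set $P$ of links is the set of junctions incident with both $L_X\cap P$ and $L_X\setminus P$. Since $x^X$ is closed, the check of $x^X|P$ vanishes at every junction outside the interface. The interface of a Boolean combination of sets is contained in the union of their interfaces.

Let $(X_1,X_2,X_3)$ be a tame triple with trace $S$. Its codes vanish on the flat sides, so each cluster of $S$ has an $X_i$-interface of size at most $D_0$ for every $i$. We claim that
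\begin{equation}\label{eq:inR}
\bigl(\sigma(x^{X_i}|P)\bigr)_{i=1,2,3}\in\Rcal\quad\text{if all three interfaces of $P$ have size at most }2qD_0 .
\end{equation}
Indeed, for every cluster $K$, the interfaces of $P\cap K$ have size at most $D$, so the three signatures $\sigma(x^{X_i}|(P\cap K))$ are short. At a leaf they come from an atom. At any other vertex of the tree they are the sums of those at its children. The claim follows by induction towards the root.

Let $X$ be tame and of order at most $k$. A \emph{presentation} of $X$ is a partition $(P_1,\dots,P_q)$ of the links into possibly empty sets such that each $P_j$ has an $X$-interface of size at most $qD_0$ and satisfies $\cost(x^X|P_j)\le\varepsilon k$. Its \emph{type} is
\[\bigl(\theta^X;\sigma(x^X|P_1),\dots,\sigma(x^X|P_q)\bigr).\]
This is indeed a type. The signatures are available by~\eqref{eq:inR} applied to $(X,\overline X,\emptyset)$, where $L_{\overline X}=L_X$. By~\eqref{eq:code}, every apex outside $\partial X$ is quiet, and (T3) follows.

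The three parts of a tame $k$-triple have a common presentation. To see this, weigh each link by its total contribution to the costs of the three codes. The weights are non-negative, each is at most $6s\le\varepsilon k$, and they add up to at most $3k$. Repeatedly choose a minimal cluster whose unused links weigh at least $\varepsilon k/2$, and make these links a new part. By minimality, this part weighs at most $\varepsilon k$. After at most $q-1$ steps, the remaining links weigh less than $\varepsilon k/2$, and they form the last part. Each part is a Boolean combination of fewer than $q$ clusters, which bounds its interfaces. In particular, every tame set of order at most $k$ has a presentation.

Now let $t$ be a solution. For a tame set $X$ of order at most $k$, let $\tau_0(X)$ be the value of $t$ at the type of a presentation of $X$. If $(P_i)$ and $(P'_j)$ are two presentations, then the signatures $\sigma(x^X|(P_i\cap P'_j))$ are available by~\eqref{eq:inR}. So (E1) shows that $\tau_0$ is well defined. For a tame $k$-triple, a common presentation, \eqref{eq:inR}, and (E2) give~\eqref{eq:parity}. If $|X|\le1$, then putting all links into $P_1$ is a presentation, and (E3) gives $\tau_0(X)=0$. By Theorem~\ref{extend} and Lemma~\ref{parity}, $\bw(G)>k$.
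\end{proof}

\subsection{From tangles to solutions}

A \emph{realization} of a type $(\theta;\sigma_1,\dots,\sigma_q)$ is a list of admissible vectors $x_1,\dots,x_q$ with $\sigma(x_i)=\sigma_i$. Every type has one. Its \emph{height function} is $\varphi=\theta+\sum_i\hat x_i\colon E\to\mathbb Z$. The fragments $x_i$ may overlap, so $\varphi$ need not be an indicator function. The next lemma shows that this does no harm: a large overlap saves enough to pay for all apices, and a small overlap cannot defeat the moments.

\begin{lemma}\label{levels}
If $\varphi$ is the height function of a realization of a type, then $U_j=\{\varphi\ge j\}$ has order at most $k$ for every $j\in\mathbb Z$.
\end{lemma}

\begin{proof}
Let $S_i=\partial U_i\setminus A$, and let $\mu\le k$ be the total cost of the type. By (T2), Lemma~\ref{osc}, and~\eqref{eq:coarea}, we have $\sum_i|S_i|\le\mu$. If $\sum_{i\ne j}|S_i|\ge\alpha$, then $\lambda(U_j)\le|S_j|+\alpha\le\mu$, and we are done.

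Otherwise $S=A\cup\bigcup_{i\ne j}S_i$ has at most $2\alpha\le c$ vertices. Let $E_0$ be the set of edges not incident with the giant component of $G-S$. Then $|E_0|\le s^2$. For $i\ne j$, the set $U_i$ contains all or none of $E\setminus E_0$. So any two values of $\varphi$ on $E\setminus E_0$ differ by at most one.

Let $a$ be a quiet apex, with $b$ as in the definition. Then
\[\sum_{e\in\delta(a)}\pi(\iota(e))\,(\varphi(e)-b)=0\]
for every polynomial $\pi$ of degree at most $2s^2$. Take $\pi(r)=\prod_{e\in E_0}(r-\iota(e))^2$. It vanishes on $\iota(E_0)$ and is positive elsewhere, while $\varphi-b$ does not take both signs on $E\setminus E_0$. Hence $\varphi=b$ on $\delta(a)\setminus E_0$. For $e\in\delta(a)\cap E_0$, omitting the factor of $e$ from $\pi$ now gives $\varphi(e)=b$ as well. So no quiet apex lies in $\partial U_j$, and (T3) gives $\lambda(U_j)\le k$.
\end{proof}

Now fix a $k$-tangle of which $W$ is a $\kappa$-anchor. By Lemma~\ref{levels}, we can define the \emph{median} of a height function $\varphi$ as the largest $j$ for which $\{\varphi\ge j\}$ is big. For this $j$, the set $\{\varphi\le j\}$ is big too.

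\begin{lemma}\label{invariant}
All realizations of a type have the same median.
\end{lemma}

\begin{proof}
We can pass from one realization to another by exchanging one vector at a time, and all intermediate lists are realizations. So consider two realizations that differ only in $x_i$ and $x_i'$, with height functions $\varphi$ and $\varphi'$. Put $z=\varphi-\varphi'=\hat x_i-\hat x_i'$. The common signature of $x_i$ and $x_i'$ is short. So (T1) and Lemma~\ref{osc} give
\[\osc(z)\le2\varepsilon k+\Ocal(1)\le3\varepsilon k,\]
and the equality of the anchor sums gives $\sum_{w\in W^*}z(g_w)=0$.

Let $S_j=\partial\{z\ge j\}\setminus A$ and $S=A\cup\bigcup_jS_j$. Then $|S|\le\alpha+3\varepsilon k\le k/\kappa$, and $z$ has a constant value $\zeta$ on the edges incident with $\bigc(S)$. We show that $\zeta=0$.

First, $\bigc(A)=V(G^*)$. Otherwise $|\bigc(A)|\le s$, so $\bigc(A\cup\bigc(A))$ is defined, and it would be both contained in and disjoint from $\bigc(A)$.

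Suppose that $w\in W^*$ and that exactly one of $z(g_w)$ and $\zeta$ is at least $j$. Then $S_j\ne\emptyset$, because the connected graph $G^*$ contains both $w$ and $\bigc(S)$. Moreover, $w\notin\bigc(A\cup S_j)$, because this connected set contains $\bigc(S)$ and avoids $\partial\{z\ge j\}$. As $W$ is an anchor, for each $j$ there are at most $\kappa(\alpha+1)|S_j|$ such vertices $w$. Summing over $j$, we obtain
\[|W^*|\,|\zeta|\le\sum_{w\in W^*}|z(g_w)-\zeta|\le\kappa(\alpha+1)\osc(z)\le\frac{3k}{10}<\frac k2-s<|W^*| .\]
Since $\zeta$ is an integer, $\zeta=0$.

Thus $\varphi$ and $\varphi'$ agree on a big set. If their medians were $j>j'$, then this set would have no edge in common with both of the big sets $\{\varphi\ge j\}$ and $\{\varphi'\le j'\}$, contrary to the definition of a tangle. The case $j<j'$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{engine}(ii)]
Let $t(T)$ be the median of any realization of $T$, taken modulo $2$. This is well defined by Lemma~\ref{invariant}.

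For (E1), choose an admissible vector for every entry of the array. The row sums realize $T$, the column sums realize $T'$, and the two height functions coincide.

For (E2), choose three balanced vectors for each $j$. This gives realizations of $T_1,T_2,T_3$ whose height functions satisfy $\varphi_1+\varphi_2+\varphi_3=1$. Let $j_1,j_2,j_3$ be their medians. The three big sets $\{\varphi_i\ge j_i\}$ have a common edge, so $j_1+j_2+j_3\le1$. The three big sets $\{\varphi_i\le j_i\}$ also have a common edge, so $j_1+j_2+j_3\ge1$.

For (E3), the realization $x^X,0,\dots,0$ has the indicator function of $X$ as its height function. Since $X$ is small, the median is $0$.
\end{proof}

\section{Conclusion}\label{sec:end}

Branchwidth can be computed exactly in polynomial time on every proper minor-closed class. Two algorithmic questions remain.

First, the exponent of our running time depends on $H$. We give no explicit bound on it, since Lemma~\ref{unbreakable} relies on well-quasi-ordering. The approximation algorithms of~\cite{TW,GSTW} have an exponent independent of $H$. Can branchwidth be computed exactly in time $f(H)\cdot n^{\Ocal(1)}$ with an absolute exponent? We do not know the answer even when the parameter is the Euler genus of the input.

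Second, our algorithm outputs the value $\bw(G)$. It certifies the upper bound by inconsistent linear systems, and we do not know how to turn these into an optimal branch decomposition in polynomial time.

\end{document}
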